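# Universality of the short-range Ising spin glass on the three-dimensional diamond lattice: a proof

Claude

*Autonomous unpublished manuscript*

The Migdal-Kadanoff renormalization of the Ising spin glass is analysed rigorously on the diamond hierarchical lattice of fractal dimension $d_f=3$. Among symmetric unimodal distributions there is exactly one nontrivial fixed point, and it has exactly one relevant direction and no marginal one. Every symmetric unimodal distribution of finite variance whose nonzero bonds percolate has a single critical temperature, at which it flows to this fixed point. The exponents $\nu$ and $\beta$ exist and are the same for all these distributions, which include the Gaussian, uniform and exponential ones.

Whether the critical exponents of a short-range spin glass depend on the distribution of its couplings has long been debated [1]. The simplest testing ground is the Migdal-Kadanoff scheme [2], which is exact on diamond hierarchical lattices (DHL). For $d_f=3$, numerical exponents at first appeared to depend on the distribution [3]. Nogueira, Coutinho, Nobre and Curado [4] then followed four distributions numerically, saw them approach a common saddle point, and measured equal exponents near it. Analytical control of the flow was first obtained for a very large number of branches [5,6]. In that regime Kamphorst [7] constructed a hyperbolic fixed point that is unique near a Gaussian of nonzero mean. For $d_f=3$, which has only four branches, the strongest rigorous result known to us is due to Pei [8]. It establishes spin-glass order at low temperature for couplings with a bounded density and, with computer assistance, at $T\le6/7$ for Gaussian couplings. It does not treat the critical point.

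Here the scenario proposed in [4] is proved for $d_f=3$ and an infinite-dimensional class of distributions. The DHL with $N$ generations is obtained from one bond $AB$ by replacing, $N$ times, every bond with four parallel paths of two bonds. The Hamiltonian is $-\sum_{\langle ij\rangle}J_{ij}\sigma_i\sigma_j$, with independent copies $J_{ij}$ of a symmetric variable $J$, and $k_B=1$. Decimation sends the law $P$ of $J/T$ to the law $RP$ of
$$\sum_{i=1}^4X_i\star Y_i,\qquad x\star y=\operatorname{artanh}(\tanh x\tanh y),\tag{1}$$
where the $X_i,Y_i$ are independent with law $P$.

Let $\mathcal U$ be the set of symmetric unimodal laws of finite variance. Such a law has a density that is nonincreasing in $|x|$, and possibly an atom at $0$. Let $p_c\approx0.282$ be the percolation threshold, the root in $(0,1)$ of $1-p=(1-p^2)^4$. The correlation length is defined, with free roots, by
$$\xi^{-1}=-\lim_N2^{-N}\ln\mathbb E\langle\sigma_A\sigma_B\rangle^2 .$$
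With $\sigma_A=\sigma_B=1$, the Edwards-Anderson parameter $q_N$ is the average of $\mathbb E\langle\sigma_i\rangle^2$ over all interior sites or, as in [3], over those of a shortest path from $A$ to $B$. We write $q(T)$ for either $\liminf q_N$ or $\limsup q_N$.

**Theorem.** *(i) $R$ has exactly one fixed point $P^*\ne\delta_0$ in $\mathcal U$. It is a mixture of centred Gaussians. The linearization of $R$ at $P^*$ has a simple eigenvalue $\lambda\in(1,2)$, and the rest of its spectrum is a compact subset of $[0,1)$.*

*(ii) If the law of $J$ is in $\mathcal U$ and $\Pr(J\ne0)>p_c$, there is $T_c\in(0,\infty)$ with the following property. The renormalized couplings tend to $0$ for $T>T_c$, converge in law to $P^*$ at $T=T_c$, and diverge in probability for $T<T_c$.*

*(iii) For every such $J$,*
$$\xi=(T-T_c)^{-\nu+o(1)}\ \ (T\downarrow T_c),\qquad q=(T_c-T)^{\beta+o(1)}\ \ (T\uparrow T_c),$$
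*and $q_N(T_c)=2^{-N(\beta/\nu+o(1))}$. The exponents are*
$$\nu=\frac{\ln2}{\ln\lambda},\qquad\beta=\frac{\ln(1/\Lambda)}{\ln\lambda},$$
*where $\Lambda\in(\frac12,1)$ is the spectral radius of the operator (18) at $P^*$.*

We first show that every fixed point in $\mathcal U$ is a Gaussian mixture. This gives bounds strong enough to prove that each one is a saddle with a single unstable direction. Uniqueness then follows from connectedness, and the exponents are derived last. All decimal constants come from evaluating the closed expressions shown.

For a given $P$, the variables $X,Y$ are independent with law $P$, $S=X\star Y$, and $W$ is a sum of three further independent copies of $S$. We put
$$v=\mathbb EX^2,\qquad m_k=\mathbb E\tanh^{2k}X,\qquad\varphi(\omega)=\mathbb E\cos\omega S,\qquad\ell=\ln\cosh .$$
The law of $cX$ is $cP$, and $Z,Z'$ are independent standard Gaussians.

One has $x\star y=\frac12[\ell(x+y)-\ell(x-y)]$. For $x,y>0$ this lies between $\min(x,y)-1$ and $\min(x,y,xy)$, and
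$$x\star y<(x\partial_x+y\partial_y)(x\star y)<2\,x\star y.\tag{2}$$
The first inequality holds because $z\tanh z-\ell(z)$ increases with $|z|$. The second follows from strict concavity in each variable.

The polynomial
$$g(z)=(1-z^4)^2-(1-z)=z-2z^4+z^8$$
will appear repeatedly. It is positive on $(0,z_c)$ and negative on $(z_c,1)$, where $z_c=1-p_c^2>0.92$.

For real $\alpha\ge1$, let $U_\alpha$ have density proportional to $(1-x^2)_+^{\alpha-1}$. Let $\mathcal C_\alpha$ be the set of laws of $rU_\alpha$, with an independent *radius* $r\ge0$. The law of the radius is unique, also for signed mixtures, because
$$\mathbb E|U_\alpha|^{2z}=\frac{\Gamma(z+\frac12)\Gamma(\alpha+\frac12)}{\Gamma(\frac12)\Gamma(z+\alpha+\frac12)}\tag{3}$$
has no imaginary zeros. The classes are convex, weakly closed and decreasing in $\alpha$. The class $\mathcal C_1$ consists of all symmetric unimodal laws. Since $\sqrt{2\alpha}\,U_\alpha\to Z$, the intersection of all the classes consists of the Gaussian mixtures $\sqrt V Z$.

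**Lemma 1.** *Each $\mathcal C_\alpha$ is closed under $+$ and $\star$ of independent variables.*

*Proof.* For sums this is Kingman's convolution [9]: radii $a,b$ combine into a radius $r$ with
$$r^2=a^2+b^2+2abU_\alpha.\tag{4}$$

For $\star$, put $n=\alpha-1$ and let $\mathcal M$ be the cone of positive mixtures of the functions $y\mapsto(y_0-y)_+^n$ on $(0,\infty)$. A symmetric density $f$ is in $\mathcal C_\alpha$ exactly when $f(\sqrt y)\in\mathcal M$. By the beta integral, $\mathcal M$ contains $(y_0-y)_+^{n'}$ for all $n'\ge n$. We need three properties; compare [10].

(a) $\mathcal M$ is stable under multiplication by completely monotone functions. To see this, expand $e^{-sy}=e^{-sy_0}e^{s(y_0-y)}$ in powers of $y_0-y$.

(b) $\mathcal M$ is stable under products. The hypergeometric series of the Legendre function $\mathsf P_n$ gives, for $t,d>0$,
$$t^n(1+t/d)^n=t^n+\int_0^t(t-s)^n\,d\mathsf P_n(1+2s/d),$$
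and $\mathsf P_n$ is nondecreasing on $[1,\infty)$.

(c) If $\chi$ is a nonconstant complete Bernstein function, then $(\chi(y_0)-\chi(y))_+^n\in\mathcal M$. Indeed, $(\chi(y_0)-\chi(y))/(y_0-y)$ is a Stieltjes function, so its positive powers are completely monotone [11], and (a) applies.

It suffices to treat the densities $f_1,f_2$ of $aU_\alpha,bU_\alpha$ with $a,b>0$. The variable $u=-\ln\tanh s$ is additive under $\star$. Hence the resulting density at $s>0$ is proportional to
$$\int_0^1u\,[\coth\theta u+\coth(1-\theta)u]\,f_1(x_\theta)f_2(x_{1-\theta})\,d\theta,\qquad\tanh x_\theta=(\tanh s)^\theta.\tag{5}$$
With $\theta=e^{-t}$ and $z=e^{-2x}$, the function $x_\theta$ solves
$$\frac{dx}{dt}=\frac{(1-z^2)\operatorname{artanh}z}{2z}=\frac12-\sum_{k\ge1}\frac{z^{2k}}{4k^2-1},\qquad x(0)=s.$$
On $\operatorname{Re}x>0$ this vector field is holomorphic and bounded, has positive real part, and is real on the real axis. Its flow therefore preserves the first quadrant.

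Thus $\chi(y)=x_\theta(\sqrt y)^2$ preserves the upper half-plane and increases from $0$ to $\infty$ on the positive axis. So it is a complete Bernstein function [11, Theorem 6.2], and (c) applies to $f_1$ and $f_2$ in (5). Finally,
$$u\coth\theta u=\theta^{-1}(1+z^2)z^{-1}\operatorname{artanh}z$$
is a series with nonnegative coefficients in $z=e^{-2\sqrt\chi}$, so it is completely monotone in $y=s^2$. By (a) and (b), the density (5) is in $\mathcal M$. ∎

Write $P\preceq P'$ if $|X|$ is stochastically smaller than $|X'|$. For symmetric unimodal $W$, the variable $|s+W|$ increases stochastically with $|s|$ (Anderson's inequality [12]). Replacing the summands of (1) one at a time, and using (2), we obtain on $\mathcal U$
$$P\preceq P'\Rightarrow RP\preceq RP',\qquad R(cP)\succeq cRP\quad(c\ge1).\tag{6}$$
The invariance of unimodality and the first statement in (6) are already in [8]. Conditioning on the four radii in $\mathcal C_1$ also gives
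$$\Pr(|S_1+\dots+S_4|\le s)\le\Pr(|S|\le s')^4+s/s'.\tag{7}$$

The next argument increases $\alpha$ continuously. It is modelled on the sliding method and the maximum principle for small domains [13].

**Lemma 2.** *A fixed point $P\ne\delta_0$ in $\mathcal U$ is a Gaussian mixture with no atom at $0$.*

*Proof.* We have $\mathbb ES^2=v/4$ and $\mathbb ES^4\le\mathbb EX^2Y^2=v^2$. The Cauchy-Schwarz inequality for the radius of $S$ in $\mathcal C_1$ gives
$$\Pr(S\ne0)\ge\frac95\,\frac{(\mathbb ES^2)^2}{\mathbb ES^4}\ge\frac9{80}>1-z_c.\tag{8}$$
The number $z=\Pr(S=0)$ satisfies $g(z)=0$, so $z=0$.

From $|S|\le|XY|$ we get $v\ge\frac14$. A finite essential supremum $M\ge\frac12$ would satisfy $M=2\ell(2M)\ge4\ell(1)M>M$. So $X$ is unbounded.

Let $n(\delta)=\Pr(|X|\le\delta)$. For $\delta\le1$ we have $\Pr(|S|\le\delta^2/4)\le2n(\delta)$, and (7) gives
$$n(\delta^3)\le16n(\delta)^4+4\delta .$$
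Choose $\delta_0\le2^{-30}$ with $n(\delta_0)\le1/32$, and define $\gamma$ by $\delta_0^\gamma=1/32$. Then $n(\delta)\le\delta^\gamma$ along $\delta_0,\delta_0^3,\delta_0^9,\dots$. Consequently $\Pr(|S|\le\delta)$ is bounded by a constant times a positive power of $\delta$.

The set of $\alpha$ with $P\in\mathcal C_\alpha$ is an interval containing $1$. It is closed, by tightness of the radii. It remains to show that if it contains $\alpha$, then it contains $\alpha+\epsilon$ for small $\epsilon>0$.

Let $\mu$ be the law of the radius of $P$ in $\mathcal C_\alpha$. It is given by (4), where $a,b$ are independent radii of $S_1+S_2$. These are unbounded, so $\mu$ has an almost everywhere positive density. They have finite variance, and $\Pr(a\le\delta)\le\Pr(|S|\le\delta)$ by Anderson's inequality. Let $\mu_t$ be the law of $e^{-t/2}r$. The density of $U_\alpha$ has bounded variation, so in total variation
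$$\|\mu-\mu_t\|\le\mathbb E\min\{2,\,Ct(a+b)^2/(ab)\}\le C't^{\gamma'}$$
for some $\gamma'>0$. With $\kappa=\alpha+\frac12$, define
$$\mu'=\mu+\frac{\epsilon\,\Gamma(\kappa)}{\Gamma(\kappa+\epsilon)\Gamma(1-\epsilon)}\int_0^\infty(\mu-\mu_t)\frac{e^{-(\kappa+\epsilon)t}\,dt}{(1-e^{-t})^{1+\epsilon}}.$$
Then $\|\mu'-\mu\|=O(\epsilon)$. By the beta integral, passing from $\mu$ to $\mu'$ multiplies $\int r^{2z}d\mu$ by
$$\frac{\Gamma(\kappa)\Gamma(\kappa+\epsilon+z)}{\Gamma(\kappa+\epsilon)\Gamma(\kappa+z)}.$$
By (3), $\mu'$ is therefore a signed radius law for $P$ at index $\alpha+\epsilon$.

Suppose that its negative part $\mu^-$ has mass $\eta>0$, and let $\mathcal N$ be the set where the density of $\mu'$ is negative. Since $\mu(\mathcal N)\le\|\mu'-\mu\|$, the Lebesgue measure of $\mathcal N$ in any bounded interval tends to $0$ with $\epsilon$.

Insert $\mu'=\mu^+-\mu^-$ into the eight arguments of $P=RP$. By Lemma 1 and uniqueness of the radius, $\mu'$ is a signed sum of positive measures in which every negative term contains a factor $\mu^-$. Therefore
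$$\eta\le8\eta\,\|\mu'\|^7\Pr(r\in\mathcal N).\tag{9}$$
Here $r$ is the radius of (1) at index $\alpha+\epsilon$, when $X_1$ has radius law $\mu^-/\eta$ and the other seven inputs have radius law $|\mu'|/\|\mu'\|$.

The laws of these seven inputs tend to $P$. Let $a,b$ now be the radii of $S_1+S_2$ and $S_3+S_4$. They are tight as $\epsilon\to0$, because $|S_i|\le|Y_i|$. So are $1/a$ and $1/b$, by Anderson's inequality applied to $S_2$ and $S_4$. For $a,b$ in a compact subset of $(0,\infty)$, formula (4) gives $r$ a uniformly bounded density with bounded support. Hence $\Pr(r\in\mathcal N)\to0$, and (9) is impossible for small $\epsilon$. Thus $\mu'\ge0$. ∎

We next introduce a Hilbert space in which both operations in (1) are multiplications. Let $d\rho=2\,d\omega/[\omega\sinh(\pi\omega/2)]$ on $(0,\infty)$. The Fourier transform of $\ell''=\operatorname{sech}^2$ gives $\int(1-\cos\omega x)\,d\rho=2\ell(x)$. It follows that
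$$\sum_{k\ge1}\frac{\tanh^{2k}x\,\tanh^{2k}y}{k}=\int(1-\cos\omega x)(1-\cos\omega y)\,d\rho,$$
since both sides equal $2\ell(x)+2\ell(y)-\ell(x+y)-\ell(x-y)$. This is an analogue of the duality rule of coding theory [14].

The sequences $(\tanh^{2k}x)_k$ span a dense subspace for the norm $\|f\|^2=\sum f_k^2/k$. The functions $1-\cos\omega x$ do so in $L^2(\rho)$. We may thus identify the two spaces, calling the result $\mathcal H$ and the common vector $e_x$. A law is represented by $[P]=\mathbb Ee_X$, and its sequence coordinates are the $m_k$. Convergence in $\mathcal H$ implies weak convergence. The converse holds for bounded variances, since $\|e_x\|\le|x|$.

Let $D$ denote multiplication of sequences by $m_k$, which is a compact operator. The law of $S$ has coordinates $m_k^2$, or equivalently $1-\varphi$, and $[RP]=1-\varphi^4$. For any two symmetric laws of finite variance,
$$[RP]-[RP']=(\varphi^3+\varphi^2\varphi'+\varphi\varphi'^2+\varphi'^3)(D+D')([P]-[P']),\tag{10}$$
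where primes refer to $P'$. As $P,P'$ approach a fixed point, the first factor converges strongly and the second converges in norm to a compact operator. Their product thus converges in norm to the linearization
$$L=8\varphi^3D .$$

**Lemma 3.** *At a fixed point $P\ne\delta_0$ in $\mathcal U$, one has $v<\frac83$ and $\mathbb ES^4\le\frac5{12}v^2$.*

*Proof.* By Lemmas 1 and 2 we may write, in law, $X=\sqrt VZ$ and $S=\sqrt{v\Theta/4}\,Z$. Here
$$\mathbb E\Theta=1,\qquad\mathbb E\Theta^2=\frac{16\,\mathbb ES^4}{3v^2},\qquad\mathbb EV^2=\frac{v^2}4(3+\mathbb E\Theta^2).$$
Put $w=v\omega^2/8$. If $\mathbb E\Theta^2\le1/p$, then
$$e^{-w}\le\varphi\le\varphi_p:=1-p+pe^{-w/p}.\tag{11}$$
Both bounds are Jensen's inequality. For the second, apply it to the convex decreasing function $(1-e^{-w\Theta})/\Theta$ under the law weighted by $\Theta$.

Let $c_j(a)=\mathbb E(\sqrt aZ\star\sqrt aZ')^j/a^{j/2}$. By (2), $c_2$ and $c_4$ increase with $a$. Their limits are the corresponding moments of $\min(|Z|,|Z'|)$, namely $1-2/\pi$ and $3-8/\pi<0.4536$. Since $\operatorname{artanh}^4$ has nonnegative Taylor coefficients, Cauchy-Schwarz gives
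$$\mathbb ES^4\le\Big(\mathbb E\big[V\sqrt{c_4(V)}\big]\Big)^2\le v\,\mathbb E[Vc_4(V)].\tag{12}$$
Hence $\mathbb E\Theta^2\le2.42$ and $\mathbb EV^2\le1.355v^2$, and (11) holds with $p=2/5$.

The sum $\sum m_k^2/k$ equals $\|[P]\|^2=\int(1-\varphi^4)^2d\rho$. It also equals $2\mathbb E\ell(S)=\int(1-\varphi)\,d\rho$. So we have the sum rule $\int g(\varphi)\,d\rho=0$.

Suppose that $v\ge8/3$. The measure $d\rho$ is proportional to $\prod_k(1+\omega^2/4k^2)^{-1}w^{-3/2}dw$. The logarithmic derivative of the product with respect to $w$ is at least $-\pi^2/8>-5/4$. Since $g(\varphi)$ changes sign once, from negative to positive, the sum rule implies
$$I(\varphi):=\int_0^\infty g(\varphi)\,w^{-3/2}e^{-5w/4}dw\le0.\tag{13}$$

On the other hand, let $B_n$ be binomial with parameters $(n,2/5)$ and $b_n=\mathbb E\sqrt{B_n+1/2}$. To five decimals, $b_1=0.91416$, $b_4=1.40302$ and $b_8=1.88532$. Using $\int_0^\infty(1-e^{-sw})w^{-3/2}dw=2\sqrt{\pi s}$, we find
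$$I(\varphi_{2/5})=\sqrt{10\pi}\,(2b_4-b_1-b_8)>0.036 .$$

The function $g$ increases, decreases and increases again on $[0,1]$, with turning points in $(0.51,0.52)$ and $(0.96,0.97)$. Also $g'\le1$ and $g(0.42)>g(0.6)\ge g(\varphi_{2/5})$. We bound $\Delta=g(\varphi_{2/5})-g(\varphi)$ in three cases.

- If $\varphi\ge0.6$, then $\Delta>0$ requires $\varphi_{2/5}>0.96$, hence $w<0.043$. In that case $\Delta\le\varphi_{2/5}-e^{-w}\le\frac34w^2$.
- If $0.42\le\varphi<0.6$, then $\Delta\le0$.
- If $\varphi<0.42$, then $w>0.86$ and $\Delta\le g(0.42)-g(e^{-w})\le(w-0.86)/4$. Here we used $zg'(z)\le z-7z^4<\frac14$ for $z\le0.42$.

Since $(w-0.86)w^{-3/2}<0.416$,
$$I(\varphi_{2/5})-I(\varphi)\le\tfrac12(0.043)^{3/2}+\tfrac15(0.416)e^{-1.075}<0.033 .$$
This contradicts (13), so $v<8/3$.

To improve (12), put $\sigma^2=2a$. The variable $\sqrt aZ\star\sqrt aZ'$ is half the difference of two independent copies of $\ell(G)$, where $G=\sigma|Z|$. Thus $c_2=\operatorname{Var}\ell(G)/\sigma^2$ and $c_4=\mu_4/(2\sigma^4)+\frac32c_2^2$, where $\mu_4$ is the fourth central moment of $\ell(G)$.

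Both $\ell(G)$ and $G-\ell(G)$ increase with $G$. By convexity and Chebyshev's covariance inequality, $\mu_4$ is at most the fourth central moment of $G$, which is $(3-4/\pi-12/\pi^2)\sigma^4<0.511\sigma^4$.

With $d(x)=\ln(1+e^{-2x})$ we have $\ell(G)=G+d(G)-\ln2$, so
$$\operatorname{Var}\ell(G)\le\operatorname{Var}G+\mathbb E[d(G)(2G+d(G))]-2\,\mathbb EG\,\mathbb Ed(G).$$
On $(0,\infty)$, $\int d=\pi^2/24$, $\int x^2d=7\pi^4/2880$ and $\int d\,(2x+d)=\zeta(3)/2$. Bounding $e^{-x^2/2\sigma^2}$ between $1-x^2/2\sigma^2$ and $1$ gives
$$c_4\le0.2555+\frac32\Big(0.3634-\frac{0.5235}{\sigma^2}+\frac{0.48}{\sigma^3}+\frac{0.151}{\sigma^4}\Big)^2.\tag{14}$$

TABLE I. Bounds on $c_4$ from (14), monotonicity and the limit $3-8/\pi$.

| range of $\sigma^2$ | 0–4 | 4–6 | 6–8 | 8–10 | 10–13 | 13–20 | $\ge20$ |
|---|---|---|---|---|---|---|---|
| upper bound on $c_4$ | 0.3923 | 0.4025 | 0.4106 | 0.4167 | 0.4232 | 0.4320 | 0.4536 |
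| minimum of $0.394+0.003\sigma^2$ | 0.394 | 0.406 | 0.412 | 0.418 | 0.424 | 0.433 | 0.454 |

Table I shows that $c_4(a)\le0.394+0.006a$. By (12),
$$\mathbb ES^4/v^2\le0.394+0.006\cdot1.355\cdot\tfrac83<\tfrac5{12}.\qquad∎$$

**Lemma 4.** *At a fixed point $P\ne\delta_0$ in $\mathcal U$, the spectrum of $L$ is as stated in (i). The left eigenvector $\psi$ for $\lambda$ can be chosen so that $\psi(x):=\langle\psi,e_x\rangle$ is nondecreasing in $|x|$ and $\mathbb E[X\psi'(X)]>0$.*

*Proof.* The compact operator $L$ has the same nonzero eigenvalues, with multiplicities, as the nonnegative self-adjoint operator $\tilde L=8D^{1/2}\varphi^3D^{1/2}$. We first show that $\tilde L<1$ on a subspace of codimension one.

By Lemma 3, (11) holds with $p=0.45$. As a function of $y=v\omega^2$, the quantity $Q=8\varphi_{0.45}^3-8(0.55)^3$ is a positive combination of $e^{-iy/3.6}$, $i=1,2,3$. Any random $i\in[1,3]$ satisfies $\mathbb Ei^2\le4\mathbb Ei-3\le\frac43(\mathbb Ei)^2$. Hence $2QQ''\le3Q'^2$, which means that $Q^{-1/2}$ is convex.

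At $y=3.6\ln2$ we have $Q=2.392875$ and $Q'=-0.9009375$. The tangent there gives $Q^{-1/2}\ge0.342+0.121y$. Writing $H$ for multiplication by $\omega^2$, we obtain
$$8\varphi^3\le\tfrac43+K^{-2},\qquad K=0.342+0.121\,vH.\tag{15}$$

The identity $He_x=(\partial_x^2e_x)|_{x=0}-\partial_x^2e_x$ shows that $H$ is tridiagonal in sequence coordinates, with
$$\langle f,Hf\rangle=\sum_{k\ge0}2(2k+1)(f_{k+1}-f_k)^2,\qquad f_0=0.\tag{16}$$
Finite sequences form a core, because they correspond to polynomials in $\omega^2$ vanishing at $0$ and $\rho$ decays exponentially.

Since $\operatorname{sech}^2x\ge e^{-x^2}$, Jensen's inequality gives $1-m_1\ge(1+2v)^{-1/2}$. For $v\le8/3$ this is at least $(1+0.4v)/(1+1.6v)$. Hence $m_1<3/4$, and the diagonal operator $E=D(1-\frac43D)^{-1}$ satisfies $E\le1.2v$. By (15), it suffices to prove that the second singular value of $E^{1/2}K^{-1}$ is less than $1$.

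Take $j=2$ if $v\le1.8$ and $j=3$ otherwise. Let $K_0$ be the compression of $K$ to $\{f_j=0\}$, and extend $K_0^{-1}$ by zero. By Schur's formula, $K^{-1}-K_0^{-1}$ has rank one. By compactness, it is therefore enough to prove $\langle f,Ef\rangle<\|K_0f\|^2$ for $f\ne0$. The operator $K_0$ splits into the blocks $k<j$ and $k>j$.

*The block $k<j$.* For $j=2$, $H$ equals $8$ on this block. For $j=3$ it is $\begin{pmatrix}8&-6\\-12&32\end{pmatrix}$, with least eigenvalue $20-\sqrt{216}>5.3$. The claim follows from $(0.342+0.968v)^2>1.2v$ for all $v$, and from $(0.342+0.641v)^2>1.2v$ for $v\ge1.8$.

*The block $k>j$.* We use a discrete form of Bargmann's bound [15]. Put $h_k=\sum_{i\le k}1/(2i-1)$. Differentiating twice shows that
$$\sum_k\frac{h_k}k\tanh^{2k}x=x^2,\qquad\Xi(x):=\sum_{k>j}\frac{h_k-h_j}k\tanh^{2k}x\quad\text{satisfies}\quad\Xi''=2\tanh^{2j}x .$$
The first identity gives $\sum h_km_k^2/k=v/4$. The weights $h_k/k$ begin with $1,\frac23,\frac{23}{45},\frac{44}{105}$, and $m_k$ decreases. So $m_{j+1}<0.51$ in both cases.

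On $[0,0.51]$ one has $m/(1-\frac43m)\le0.06+6m^2$. Indeed, the cubic $0.06-1.08m+6m^2-8m^3$ exceeds $0.002$ at both endpoints and at its local minimum $m=0.1177\ldots$.

The maximum of $\tanh^jx/x$ occurs where $\sinh2x=2jx$. This point lies in $(1.08,1.1)$ for $j=2$ and in $(1.41,1.42)$ for $j=3$. The maxima are thus below $\tanh^2(1.1)/1.08<0.6$ and $\tanh^3(1.42)/1.41<0.5$, respectively. In both cases $v\tanh^{2j}x\le\frac23x^2$. Hence $v\,\Xi(x)\le x^4/9$, and Lemma 3 gives $\mathbb E\Xi(S)\le5v/108$.

For $f$ in this block, (16) and Cauchy-Schwarz give $f_k^2\le\frac12(h_k-h_j)\langle f,Hf\rangle$. Therefore
$$\langle f,Ef\rangle\le0.06\|f\|^2+3\,\mathbb E\Xi(S)\,\langle f,Hf\rangle\le0.06\|f\|^2+\tfrac5{36}v\langle f,Hf\rangle .$$
This is less than $\|K_0f\|^2$, because $5/36<0.14$ and $(0.342+0.121y)^2-0.06-0.14y$ has negative discriminant. So $L$ has at most one eigenvalue in $[1,\infty)$.

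For the top eigenvalue we use the Krein-Rutman theorem [16]. If a compact operator of positive spectral radius preserves a closed pointed convex cone with dense span, then this radius is an eigenvalue, with a right eigenvector in the cone and a left eigenvector in the dual cone. Take the cone generated by $e_b-e_a$, $b>a\ge0$. Since $Le_x=8\mathbb E(e_{x\star Y+W}-e_W)$, Anderson's inequality shows that $L$ preserves it.

We obtain $\lambda$ and a nonconstant $\psi(x)$ that is nondecreasing in $|x|$. Its derivative is bounded and continuous, as $\|\partial_xe_x\|^2\le2$. Since $X$ has a positive density, $\mathbb E[X\psi'(X)]>0$. Put $\Psi(s)=\mathbb E\psi'(s+W)$, so that $s\Psi(s)\ge0$. The fixed-point equation and the eigenvalue equation give
$$\mathbb E[X\psi'(X)]=4\mathbb E[S\Psi(S)],\qquad\lambda\,\mathbb E[X\psi'(X)]=4\mathbb E[(X\partial_XS+Y\partial_YS)\Psi(S)].$$
By (2), $1<\lambda<2$. ∎

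We turn to the global flow. From $\tanh^2x=\frac12\int(1-\cos\omega x)\omega^2d\rho$, and from $\varphi\ge-\frac14$ for mixtures of uniform laws, we get
$$\tfrac34m_1(P)^2\le m_1(RP)\le4m_1(P)^2\qquad(P\in\mathcal U).\tag{17}$$
Call $P$ *paramagnetic* if some iterate has $m_1<\frac14$; then $R^nP\to\delta_0$. Call it *ordered* if some iterate has $\Pr(|X|>x_0)>\frac45$, with $x_0$ as in the next lemma. Otherwise call it *critical*. The first two properties are weakly open, and by (6) they are monotone for $\preceq$.

**Lemma 5.** *There are constants $x_0,C$ such that the following hold in $\mathcal U$.*

*(a) If $P$ has $\Pr(|X|>x_0)>\frac45$, then $R^nP$ has $\Pr(|X|\le n)\le Cn^{-2}$.*

*(b) If $c_i\to\infty$ and $c_i^{-1}P_i$ converges to a law with $\Pr(X\ne0)>p_c$, then $P_i$ is ordered for large $i$.*

*(c) Every critical orbit converges in $\mathcal H$ to a fixed point other than $\delta_0$.*

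*Proof.* (a) Let $R_0P=\lim_{c\to\infty}c^{-1}R(cP)$ be the zero-temperature map, in which $|x\star y|$ is replaced by $\min(|x|,|y|)$. It preserves $\preceq$ and Gaussian mixtures. On the same inputs, the outputs of $R^k$ and $R_0^k$ differ by at most a constant $C_k$.

For a Gaussian mixture put $h=\mathbb EV^2/v^2$. The function
$$\frac{\mathbb E\min(aZ^2,bZ'^2)}a=\int_0^\infty2s\Pr(|Z|>s)\Pr\big(|Z'|>s\sqrt{a/b}\big)\,ds$$
is convex in $a$. Jensen's inequality under the weighted law, in each variable in turn, gives $\mathbb E\min(X^2,Y^2)\ge(1-2/\pi)v/h$. As in (12), $\mathbb E\min(X^4,Y^4)\le(3-8/\pi)v^2$. So if $h\le5/4$, one step of $R_0$ multiplies $v$ by at least $1.16$ and yields $h\le6/5$.

Start from $\frac15\delta_0+\frac45\mathrm{law}(Z)$. By the Paley-Zygmund inequality, its $k$th iterate under $R_0$ has $\Pr(|X|>\epsilon\,1.07^k)\ge0.82$ for a fixed $\epsilon>0$. Conditioning $Z$ on $|Z|\le k$ changes this probability by at most $8^ke^{-k^2/2}$. A law in $\mathcal U$ with $\Pr(|X|>x)>\frac45$ dominates the truncated initial law scaled by $x/k$. Fix $k$ large and put $x_0=C_k$. Then, for $x\ge x_0$, the map $R^k$ turns $\Pr(|X|>x)>\frac45$ into $\Pr(|X|>2x)>\frac45$.

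Let $\pi_i(s)=\Pr(|X|\le s)$ under $R^iP$, so that $\pi_{jk}(2^jx_0)<\frac15$. By (7), for $s\ge1$,
$$\pi_{i+1}(s)\le\tfrac14\pi_i(2n^2s)+n^{-2}\qquad\text{whenever }\pi_i(2n^2s)\le\tfrac14 .$$
Apply this from step $jk$ to step $n$, where $\log_2n\le n-jk\le\log_2n+k$. For large $n$ we have $n(2n^2)^{n-jk}\le2^jx_0$, and so $\pi_n(n)\le2n^{-2}$.

(b) Under $R_0$, the number $z=\Pr(S=0)$ becomes $z-g(z)$. It starts below $z_c$, so it tends to $0$. Some $R_0$-iterate of the limit law therefore has $\Pr(|X|>\epsilon)>\frac45$ for some $\epsilon>0$. Weak continuity and the bound $C_k$ give the claim.

(c) If the variances $v_n$ were unbounded, there would be times with $v_{n+1}\ge v_n$ and $v_{n+1}\to\infty$. At these times $S/\sqrt{v_{n+1}}$ has second moment $\frac14$ and fourth moment at most $1$. Any limit law obeys (8), so (b) would make the orbit ordered. Hence a critical orbit has bounded variance and is relatively compact in $\mathcal H$.

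In analogy with the potential functional of [14], define
$$F(P)=\frac23\sum_k\frac{m_k^3}k-\int\Big[1-\varphi-\frac{1-\varphi^5}5\Big]d\rho .$$
It is bounded along the orbit. Let primes refer to $RP$, and put $\Delta^2=\int(\varphi'-\varphi)^2d\rho=\sum(m_k'^2-m_k^2)^2/k$. As a function of $1-\varphi$, the integrand has first derivative $1-\varphi^4=[RP]$ and second derivative $4\varphi^3\ge-\frac1{16}$. Taylor's formula gives
$$F(P)-F(RP)\ge\sum_k\frac{(m_k'-m_k)^2(m_k'+2m_k)}{3k}-\frac{\Delta^2}{32}\ge\Big(\frac16-\frac1{32}\Big)\Delta^2 .$$
So the steps of the orbit tend to zero. Its limit set is connected and consists of fixed points with $m_1\ge\frac14$. These are isolated by (10), because $1$ is not in the spectrum of $L$. The limit set is thus a single point. ∎

*Proof of (i) and (ii).* Let $P\in\mathcal U$ have $\Pr(X\ne0)>p_c$. Then $cP$ is paramagnetic for small $c$ and ordered for large $c$. So the critical values of $c$ form a nonempty closed interval. By (6), the limits for critical values $c<c'$ satisfy $P^*_{c'}\succeq(c'/c)P^*_c$, and are therefore distinct. Isolated points in $\mathcal H$ are countable, so *the critical value of $c$ is unique*.

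Fix a nontrivial fixed point $P^*\in\mathcal U$. For $f\in\mathcal H$ let $a=\langle\psi,f\rangle$. Let $b$ be the norm of the component of $f$ in the complementary spectral subspace, using an equivalent norm in which $L$ contracts that subspace by $\theta<1$. Take $\epsilon>0$ with $\theta+\epsilon<1<\lambda-\epsilon$. By (10), the difference of two laws in a small neighbourhood $O$ of $P^*$ evolves according to
$$|a'-\lambda a|\le\epsilon\max(|a|,b),\qquad b'\le\theta b+\epsilon\max(|a|,b).$$
Outside the cone $|a|>b$, the quantity $b$ contracts by $\theta+\epsilon$, and $|a'|\le3b$. A difference inside the cone remains there, keeps the sign of $a$, and has $|a|$ multiplied by a factor in $[\lambda-\epsilon,\lambda+\epsilon]$.

We claim:

(∗) *If $P$ is critical and close enough to $P^*$, then $[R^nP]-[P^*]$ never enters the cone, and so tends to $0$ geometrically.*

The derivative of $[cP^*]$ at $c=1$ has $a=\mathbb E[X\psi'(X)]>0$. For small $\eta$, the orbits of $(1\pm\eta)P^*$ therefore enter the two opposite halves of the cone before leaving $O$. The same holds for $(1\pm\eta)P$ when $P$ is close to $P^*$. Here $[cP]$ is continuous in $(c,[P])$, because characteristic functions are bounded and $\rho$ has an integrable tail.

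For $|c-1|\le\eta$, the orbit of $cP$ stays in $O$ up to its first entry into the cone. The sets of $c$ for which that entry has $a>0$, respectively $a<0$, are open, disjoint and nonempty. Some $c$ belongs to neither. For this $c$ the orbit converges to $P^*$, so $cP$ is critical. By uniqueness $c=1$, which proves (∗).

Now let $P^*,P^{**}$ be nontrivial fixed points in $\mathcal U$, and put $P_s=(1-s)P^*+sP^{**}$. The critical multiplier $c(s)$ of $P_s$ is continuous, since it is unique and both phases are open. By Lemma 5(c) and (∗), $\lim_nR^n(c(s)P_s)$ is locally constant on $[0,1]$. Hence $P^*=P^{**}$. Together with Lemmas 2, 4 and 5, this proves (i) and (ii). ∎

*Proof of (iii).* Put $T_c/T=1+\tau$. Let $P_n$ and $P_n^c$ be the orbits at $T$ and $T_c$, and let $(a_n,b_n)$ describe their difference. Fix a small $\epsilon$. Choose $\delta$ so small that the ball $\max(|a|,b)\le4\delta$ about $P^*$ lies in $O$ and in the range of (∗). Choose $n_0$ so that $P^c_n$ is within $\delta$ of $P^*$ for $n\ge n_0$. Constants below may depend on these choices, but not on $\tau$ or $N$.

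By (10), $|a_{n_0}|+b_{n_0}=O(|\tau|)$. If $n_0$ is large and $|\tau|$ is small, (6) and Lemma 4 give
$$|a_n|\ge\big|\mathbb E\psi((1+\tau)X)-\mathbb E\psi(X)\big|\ge c|\tau|\qquad(n\ge n_0),$$
where $X$ has law $P_n^c$. So the difference enters the cone after a bounded number of steps. The first time $n(\tau)\ge n_0$ at which $|a_n|\ge\delta$ therefore satisfies
$$\frac{\ln(1/|\tau|)}{\ln(\lambda+\epsilon)}-C\le n(\tau)\le\frac{\ln(1/|\tau|)}{\ln(\lambda-\epsilon)}+C .$$

If $O$ is small, all its laws have $m_1>\frac18$ and $\Pr(|X|>M)\le\frac18$ for a fixed $M$. The latter gives $v_{n+1}\le4M^2+v_n/2$, so the laws $P_{n(\tau)}$ have bounded variance. Their limit points as $\tau\to0$ lie in the cone, hence are not critical by (∗). By compactness and openness, a bounded number of further steps brings the orbit to $m_1<\frac18$ if $\tau<0$, and to the hypothesis of Lemma 5(a) if $\tau>0$.

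For $\tau<0$, note that $\mathbb E\langle\sigma_A\sigma_B\rangle^2=m_1(P_N)$. By (17), the limit defining $\xi$ exists and
$$|2^n/\xi+\ln m_1(P_n)|\le\ln4 .$$
At the first $n$ with $m_1<\frac18$, this gives $\xi\asymp2^n\asymp2^{n(\tau)}$. Letting $\epsilon\to0$ yields the exponent $\nu$.

For the order parameter we average the square of the local-magnetization recursion of [17]. Say that a site has type $j$ if it is removed in decimation step $j+1$. Choose one uniformly in a lattice of $n>j$ generations, whose effective coupling is $X$. Let $s_\pm$ be its magnetization when $\sigma_A=1$ and $\sigma_B=\pm1$, and define the measure
$$A_n^j(dx)=\mathbb E[s_+^2;\,X\in dx].$$
In particular, $\int f\,dA^j_{j+1}=\mathbb E[\tanh^2(X+Y)f(X\star Y+W)]$ under $P_j$.

Reflecting the lattice shows that $\mathbb E[s_+s_-\mid X]=0$. A gauge transformation at $B$ exchanges $s_+$ and $s_-$ and reverses $X$. Put $p(x)=(1+\tanh x)/2$. One generation higher, $s_+$ becomes $p(X+Y)s_++p(-X-Y)s_-$. Consequently $\int f\,dA^j_{n+1}=\int M_{P_n}f\,dA_n^j$, where
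$$M_Pf(x)=2\,\mathbb E\big[p(x+Y)^2f(x\star Y+W)\big].\tag{18}$$
With $f_n=M_{P_n}\cdots M_{P_{N-1}}1$, we get
$$q_N=\sum_{j<N}w_j\int f_{j+1}\,dA^j_{j+1}.\tag{19}$$
The fractions $w_j$ of sites of type $j$ satisfy $w_j\le2^{-j}$ and $w_0\ge\frac12$, for either definition of $q_N$. Symmetrizing in $Y$ and $W$ shows that (18) preserves the property $f\ge0$, $f(x)+f(-x)\le2$. So $f_n\le2$.

On $C[-\infty,\infty]$, the function $M_Pf$ depends continuously on $P$ for each $f$. The operator $M=M_{P^*}$ is compact, because $W$ has a density. Moreover,
$$\int M_Pf\,dP=\mathbb E\big[(1-\tfrac12\operatorname{sech}^2(X+Y))\,f(X\star Y+W)\big].\tag{20}$$
Hence the spectral radius $\Lambda$ of $M$ is at least $\frac12$. The Krein-Rutman theorem gives $u\ge0$ with $Mu=\Lambda u$. Since $W$ has a positive density, $u>0$ except at $-\infty$, where $u$ and $M1$ vanish. Equation (20) with $f=u$ shows that $\frac12<\Lambda<1$.

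For some $k$ we have $M^k1<(\Lambda+\epsilon)^k$. For small $\eta$, the function $u_\eta=(u-\eta)_+$ is positive on $[0,\infty]$ and satisfies $Mu_\eta>(\Lambda-\epsilon)u_\eta$ on its compact support. To check this, use $Mu_\eta\ge\Lambda u-\eta M1$, together with $M1\le\Lambda/2$ near $-\infty$ and a positive lower bound for $u$ elsewhere. We take $O$ so small that both inequalities persist when each factor $M$ is replaced by any $M_P$ with $P\in O$.

Let $\tau>0$, $n=n(\tau)$ and $N>n+1$. The first inequality, with $f_n\le2$ and $\Lambda>\frac12$ in (19), gives
$$q_N\le C(\Lambda+\epsilon)^n .$$

For the lower bound, (20) and Anderson's inequality give
$$\int f_i\,dP_i\ge\max\Big\{\frac12\int f_{i+1}dP_{i+1},\ \int f_{i+1}dP_{i+1}-\int\operatorname{sech}^2x\,dP_i\Big\}.$$
By Lemma 5(a), the subtracted terms sum to at most $\frac12$ over $i\ge n+C$. Since $f_N=1$, it follows that $\int f_{n+1}dP_{n+1}\ge c$.

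The law $P_{n+1}$ is unimodal, has bounded variance, and dominates $P^c_{n+1}$, which tends to the atomless law $P^*$. Outside an arbitrarily small mass, it thus has a uniformly bounded density on a fixed bounded interval $I$. Hence $\int_If_{n+1}dx\ge c$.

Likewise, $W$ under $P_n$ is unimodal, has bounded variance, and dominates laws converging to one with unbounded support. Its density is therefore bounded below on each bounded interval, uniformly for small $\tau$. By (18), $f_n\ge c\,u_\eta$. The term $j=0$ of (19) now yields
$$q_N\ge c(\Lambda-\epsilon)^n\int M_{P_1}\cdots M_{P_{n_0-1}}u_\eta\,dA_1^0 .$$
As $\tau\to0$ the integral tends to its value at $T_c$. That value is positive, because each $M_P$ preserves positivity on $[0,\infty]$ and $A^0_1$ gives this half-line positive mass.

Combining the two bounds with the estimate of $n(\tau)$ and letting $\epsilon\to0$ gives the exponent $\beta$. At $\tau=0$ the same bounds hold with $n=N$ and $f_N=1$, which gives $q_N(T_c)=\Lambda^{N+o(N)}$. ∎

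In conclusion, on the $d_f=3$ DHL a single saddle point governs the transition for all symmetric unimodal couplings of finite variance, including diluted ones, and $\nu$ and $\beta$ are universal in this class. The theorem also shows that the physical exponent $\nu$ is the one given by linearizing the flow, a procedure that was questioned in [3]. The numerical values of $\lambda$ and $\Lambda$ have not been computed here. The bimodal distribution, the fourth example of [4], is not unimodal and is not covered by (ii) and (iii). The saddle structure at $P^*$ holds among all symmetric laws of finite variance, by (10), but a proof that the critical bimodal orbit reaches $P^*$ is still missing.

[1] L. W. Bernardi, S. Prakash and I. A. Campbell, Phys. Rev. Lett. **77**, 2798 (1996).

[2] B. W. Southern and A. P. Young, J. Phys. C **10**, 2179 (1977).

[3] E. Nogueira Jr., S. Coutinho, F. D. Nobre and E. M. F. Curado, Physica A **257**, 365 (1998).

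[4] E. Nogueira Jr., S. Coutinho, F. D. Nobre and E. M. F. Curado, *Universality in short-range Ising spin glasses*, arXiv:cond-mat/9906121.

[5] E. Gardner, J. Phys. (France) **45**, 1755 (1984).

[6] P. Collet and J.-P. Eckmann, Commun. Math. Phys. **93**, 379 (1984).

[7] Kamphorst (1986), Theorem 1, as reported in Sec. 1.1 of [8].

[8] Y. R. Pei, *Positive-temperature spin-glass order on the three-dimensional Migdal-Kadanoff lattice*, arXiv:2609.38220.

[9] J. F. C. Kingman, Acta Math. **109**, 11 (1963).

[10] R. E. Williamson, Duke Math. J. **23**, 189 (1956).

[11] R. L. Schilling, R. Song and Z. Vondraček, *Bernstein Functions*, 2nd ed. (de Gruyter, Berlin, 2012).

[12] Z. W. Birnbaum, Ann. Math. Statist. **19**, 76 (1948); T. W. Anderson, Proc. Amer. Math. Soc. **6**, 170 (1955).

[13] H. Berestycki and L. Nirenberg, Bol. Soc. Brasil. Mat. **22**, 1 (1991).

[14] S. Kumar, A. J. Young, N. Macris and H. D. Pfister, *Threshold saturation for spatially-coupled LDPC and LDGM codes on BMS channels*, arXiv:1309.7543.

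[15] V. Bargmann, Proc. Natl. Acad. Sci. USA **38**, 961 (1952).

[16] M. G. Krein and M. A. Rutman, Uspekhi Mat. Nauk **3**, no. 1, 3 (1948).

[17] E. Nogueira Jr., S. Coutinho, F. D. Nobre, E. M. F. Curado and J. R. L. de Almeida, Phys. Rev. E **55**, 3934 (1997).
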